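\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\newtheorem{TheoremA}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Remark}[Lemma]{Remark}
\newtheorem{Warning}[Lemma]{Warning}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fn}{\mathfrak n}
\newcommand{\one}{\mathds 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}

\begin{document}

\title[Dilute Mott hopping with external field]{The velocity of dilute Mott hopping with external field in dimension $d\geq 3$}
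\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Mott random walk models the hopping of an electron between the impurities of a disordered solid. We place it on a Poisson point process of density $\rho$ in $\R^d$, $d\ge3$, and apply a field of intensity $\lambda=\theta\rho^{1/d}$, which is beyond the range of linear response. We determine the exponential order of the velocity $v$ as $\rho\downarrow0$:
\[
\rho^{1/d}\ln v\longrightarrow -a_c-\int_{a_c}^\infty\Big(1-\frac{\zeta(a)}{2\theta}\Big)_+da .
\]
Here $a_c$ is the critical radius of continuum percolation and $1/\zeta(a)$ is the correlation length of the finite clusters at radius $a$. As $\theta\downarrow 0$ one recovers the percolation exponent of Ohmic hopping conduction. Above a threshold, a stronger field makes the walk exponentially slower. This proves the negative differential mobility predicted for dilute hopping systems.
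\end{abstract}

\maketitle

\section{Introduction}

In a doped semiconductor at low temperature the conduction electrons are localized around the impurities, and they carry current by hopping from one impurity to another \cite{MA,AHL,SE}. A mean field treatment of the Pauli principle leads to the Mott random walk. Its states are the points $x$ of a random subset of $\R^d$, each with an energy mark $E_x$. In a field of intensity $\lambda\in[0,1)$ along the first axis, it jumps from $x$ to $y\ne x$ at rate
\begin{equation}\label{rates}
r^\lambda_{x,y}=\exp\{-|x-y|+\lambda(y^1-x^1)+u(E_x,E_y)\}.
\end{equation}
The function $u$ is bounded and symmetric, and $y^1$, the first coordinate of $y$, will be called its \emph{height}.

Without field the walk is diffusive in dimension $d\ge2$ \cite{FSS,CFP}. According to the critical path analysis of Ambegaokar, Halperin and Langer \cite{AHL}, its diffusion constant has the exponential order of the slowest hops that cannot be avoided in crossing the sample. For the low temperature limit, bounds of the predicted order were proved in \cite{FSS,FM}, and the constant was identified in \cite{F}. The walk with a field was studied in dimension one by Faggionato, Gantert and Salvi, who gave conditions for positive and for zero velocity \cite{FGS} and then proved the Einstein relation \cite{FGS2}.

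In one dimension the obstacles are long gaps, and the field helps to cross them: the ballisticity condition of \cite{FGS} becomes weaker as $\lambda$ grows. In higher dimension the walk can go around a gap, but the field can push it into a dead end. B\"ottger and Bryksin \cite{BB} and Nguyen and Shklovskii \cite{NS} predicted that, for dilute impurities, the current then \emph{decreases} when the field increases. A heuristic computation of the dominant traps in strong fields can be found in \cite{N}. (These works use the Miller--Abrahams form of the dependence on the field.) On the lattice, trapping by dead ends is well understood for the biased walk on a percolation cluster \cite{BD,BGP,Sz,FH}, and a non-monotone speed among elliptic conductances was exhibited in \cite{BGN}.

We extend critical path analysis to the non-Ohmic regime and obtain the exact exponent of the velocity. Let $d\geq3$, let the points be Poisson with small density $\rho=N^{-d}$, and let $\lambda=\theta/N$. Theorem \ref{teo1} states that
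\begin{equation}\label{law}
v=e^{-N\Phi(\theta)+o(N)},\qquad \Phi(\theta)=a_c+\int_{a_c}^\infty\Big(1-\frac{\zeta(a)}{2\theta}\Big)_+da ,
\end{equation}
where $a_c$ and $\zeta$ depend only on continuum percolation. The first term is the Ohmic exponent. The second shows that, in a field, transport depends on the whole supercritical phase and no longer on the threshold alone. We know of no earlier statement of this formula. It implies negative differential mobility (Theorem \ref{teo2}).

The formula has a simple explanation. Measure lengths in units of $N$. The walk is reversible, with weight $e^{2\theta x^1}$ at $x$ and conductance $e^{-N|x-y|+\theta(x^1+y^1)}$ between $x$ and $y$. A dead end pointing along the field must therefore be isolated from the other points by a distance $a$ that grows with the height, at rate at least $2\theta/N$. While $a$ grows by $da$, the dead end can be extended by $N\,da/2\theta$. This multiplies the time spent at its tip by $e^{N\,da}$ and its probability by $e^{-\zeta(a)N\,da/2\theta}$. The extension pays if $\zeta(a)<2\theta$, and the other values of $a$ can be skipped. The inequality $\zeta(a)<2\theta$ is the analogue of the criterion for zero speed on a percolation cluster, proposed by Barma and Dhar \cite{BD} and proved by Fribergh and Hammond \cite{FH}. Thus \eqref{law} adds up the contributions of all the percolation clusters on which the walk would be sub-ballistic.

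The upper bound on $v$ is obtained by planting this dead end in front of the walk. The lower bound is harder, since all other trapping mechanisms have to be excluded. Bounding occupation times by effective resistances, as in \cite{FGS}, is too crude here: an isolated point holds the walk for a very long time, but is rarely reached. We use reversibility to start the walk at the point in question, and estimate an exponential moment of its backtracking. Along the trajectory we follow the level of the bottleneck which separates the walk from infinity. While this level falls, the trajectory exhibits finite clusters, whose cost is given by $\zeta$. The level can rise only through unlikely jumps, and their cost cancels the gain from passing a second time through the same levels.

The percolation estimates use the renormalization of Penrose and Pisztora \cite{PP} and a contour argument in the manner of Kesten and Zhang \cite{KZ}. The law of large numbers uses regeneration times as in \cite{SZ}, with auxiliary randomness as in \cite{CZ,CP}.

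\subsection{Outline}
Section \ref{sec:main} contains the definitions and the two theorems. Section \ref{sec:perc} is about percolation only. Section \ref{sec:walk} collects general estimates on the walk. In Sections \ref{sec:range} and \ref{sec:time} we bound the number of points visited, and the time spent, below a given height. Theorem \ref{teo1} is proved in Sections \ref{sec:lln} and \ref{sec:trap}, and Theorem \ref{teo2} in Section \ref{sec:phi}. An a priori estimate is proved in Appendix \ref{app}.

\section{Mott random walk and main results}\label{sec:main}

Fix $d\ge3$, a probability measure $\nu$ on $\R$ and a bounded, symmetric, measurable function $u:\R^2\to\R$. The environment $\om$ is a Poisson process of density $\rho$ on $\R^d$, together with one extra point at the origin. The points carry independent marks with law $\nu$. Given $\om$ and $\lambda\in(0,1)$, the Mott random walk $(\mathbb Y_t)_{t\ge0}$ starts at the origin and jumps with the rates \eqref{rates}.

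To define the exponent, take a Poisson process of density one. An \emph{$a$-path} is a sequence of its points with consecutive distances at most $a$. The \emph{$a$-clusters} are the corresponding connected components. Let $a_c\in(0,\infty)$ be the critical value of $a$ for the existence of an infinite cluster. The \emph{length} of a set is the difference between its largest and its smallest height. Let $\fn(a,\ell)$ be the expected number, per unit volume, of finite $a$-clusters of length at least $\ell$, and put
\begin{gather*}
\zeta(a):=\liminf_{\ell\to\infty}-\frac1\ell\ln \fn(a,\ell)\qquad(a>a_c),\\
\Phi(\theta):=a_c+\int_{a_c}^\infty\Big(1-\frac{\zeta(a)}{2\theta}\Big)_+da\qquad(\theta>0).
\end{gather*}

\begin{TheoremA}\label{teo1}
Fix $\theta>0$ and let $\lambda=\theta\rho^{1/d}$.
\begin{itemize}
\item[(i)] For $\rho$ small enough there is a constant $v(\lambda,\rho)\in(0,\infty)$ such that, for almost every $\om$, almost surely $\mathbb Y_t/t\to v(\lambda,\rho)\,e_1$.
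\item[(ii)] The velocity satisfies
\[
\lim_{\rho\downarrow0}\rho^{1/d}\ln v(\theta\rho^{1/d},\rho)=-\Phi(\theta).
\]
\end{itemize}
\end{TheoremA}

\begin{Remark}
In the original units, let $\xi(r)=\rho^{-1/d}/\zeta(r\rho^{1/d})$ be the correlation length of the finite clusters formed by hops shorter than $r$. Set $\xi(r)=\infty$ if $r\rho^{1/d}\le a_c$. Then the theorem reads
\[
\ln \frac1v\sim\int_0^\infty\Big(1-\frac1{2\lambda\,\xi(r)}\Big)_+dr .
\]
\end{Remark}

\begin{TheoremA}\label{teo2}
Let $\theta_0:=\frac12\operatorname{ess\,inf}_{a>a_c}\zeta(a)$, which is finite.
\begin{itemize}
\item[(i)] Ohmic limit: $\Phi$ is finite, continuous and nondecreasing, and $\Phi(\theta)\to a_c$ as $\theta\downarrow0$.
\item[(ii)] Strong fields: $c\,\theta^{1/(d-1)}\le\Phi(\theta)\le C\,\theta^{1/(d-1)}$ for $\theta\ge1$, with $c,C\in(0,\infty)$ depending only on $d$.
\item[(iii)] Negative differential mobility: if $0<\theta_1<\theta_2$ and $\theta_2>\theta_0$, then there is $c>0$ such that, for all small $\rho$,
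\[
v(\theta_2\rho^{1/d},\rho)\le e^{-c\rho^{-1/d}}\,v(\theta_1\rho^{1/d},\rho).
\]
\end{itemize}
\end{TheoremA}

\subsection{Comments on the assumptions}
The rates are those of \cite{FGS}. The function $u$, and hence the temperature, is fixed while $\rho\downarrow0$, which is why $\Phi$ depends on neither $u$ nor $\nu$. The low temperature limit at fixed density is not covered. The assumption $d\ge3$ is used in \eqref{thin}, to show that long finite clusters are thin, and in the choice of scales in Subsection \ref{sub:reg}. One expects $\theta_0=0$, since the correlation length should diverge as $a\downarrow a_c$. We neither prove nor use this.

\section{Finite clusters in continuum percolation}\label{sec:perc}

In this section $\bbP$ is the law of a Poisson process of density one. Diameters refer to the sup norm, and $\Lambda(r):=[-r,r]^d$. Clusters \emph{in} a set $D$ are those of the process restricted to $D$. We use three known facts.
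\begin{itemize}
\item[(P1)] If $a<a_c$, the probability that $[0,1]^d$ meets an $a$-path of diameter at least $\ell$ decays exponentially in $\ell$ \cite[Lemma 10.2]{P}.
\item[(P2)] If $a>a_c$, then with probability tending to one as $b\to\infty$, a cube of side $b$ has an $a$-cluster that comes within distance $a$ of each face, and its other $a$-clusters have diameter less than $b/100$ (\cite{PP}, \cite[Proposition 10.13]{P}).
\item[(P3)] Let $\cS$ be a connected subset of a box of $\Z^d$, and let $W$ be a component of its complement in the box. The set of sites of $\cS$ with a neighbor in $W$ is $*$-connected, that is, connected for the sup norm (\cite[Lemma 2.1]{DP}, \cite{Ti}).
\end{itemize}

Let $\mu$ be the measure $\sum_n\frac1{n!}dx_1\cdots dx_n$ on the finite sets $\mathcal C=\{0,x_1,\dots,x_n\}$ whose lowest point is $0$. Write $\mathcal C^a$ for the $a$-neighborhood of $\mathcal C$. By the Mecke formula \cite[Theorem 4.4]{LaP},
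\begin{equation}\label{mecke}
\fn(a,\ell)=\int\one\{\mathcal C\text{ is $a$-connected and has length}\ge\ell\}\,e^{-|\mathcal C^a|}\,\mu(d\mathcal C).
\end{equation}
For clusters in $D$ the same formula holds with the volume of the part of the neighborhood that lies in $D$. Restricting \eqref{mecke} to chains whose steps lie within $a/8$ of $\frac a2e_1$, we get
\begin{equation}\label{zetaup}
\zeta(a)\le Ca^{d-1}\qquad(a>a_c).
\end{equation}

\subsection{Good cubes and contours}
A \emph{window} is a pair $a'\le a''$. A cube of side $b$ is \emph{good} for the window if it has an $a'$-cluster that comes within distance $b/100$ of each face and contains every $a''$-path in the cube of diameter at least $b/100$. Otherwise it is \emph{bad}. A good cube remains good if the window is narrowed.

Let $D$ be a product of closed intervals, possibly equal to $\R$, of lengths at least $2b$. Write each factor as a union of intervals of length $b$ whose consecutive left endpoints are between $b/20$ and $b/10$ apart. The products of these intervals are the \emph{cubes of $D$}. They are indexed by a box of $\Z^d$, which gives a meaning to neighbors and to connected sets of cubes. A \emph{layer} consists of the cubes with a given first factor.

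\begin{Lemma}\label{lem:good}
There are $c_0>0$ and $a_*\ge 1$, depending only on $d$, with the following property. Given $a_0>a_c$, there are $\eta_0>0$, $C<\infty$ and sides $b=b(a)\in[1000a,Ca]$, $a\ge a_0$, such that for every $D$, every cube of $D$ and every $n\geq1$,
\[
\bbP(\text{the cube lies in a $*$-connected set of at least $n$ bad cubes})\le e^{-c_0a^dn}.
\]
Here the window is $(a-\eta_0,a+\eta_0)$ if $a<a_*$. If $a\ge a_*$, it is $(a/2,2a)$ and $b=1000a$.
\end{Lemma}

We call these windows, and the narrower ones, \emph{admissible} for $a$.

\begin{proof}
If each cube is bad with probability at most $p$, the probability in question is at most $C^np^{n/C}$ with $C=C(d)$, by counting lattice animals and finite range of dependence. A cube of side $1000a$ is good for $(a/2,2a)$ if all its cells of side about $a/(5\sqrt d)$ are occupied. Hence $p\le Ce^{-ca^d}$, which suffices for large $a$. For fixed $a>a_c$ we can make $p$ as small as we like. Indeed, we first choose $b$ by (P2), and then $\eta$ so small that, with high probability, no two points of the cube are at a distance in $[a-\eta,a+\eta]$. We conclude by compactness of $[a_0,a_*]$.
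\end{proof}

Fix an admissible window and an $a''$-path $\Gamma$ in $D$ of diameter at least $b$. Let $U$ be the union of the $a'$-clusters in $D$ of its vertices. Consider the cubes containing an $a''$-path of points of $U$ with diameter at least $b/100$. For $y\in U$, every cube containing $D\cap(y+\Lambda(b/50))$ is of this kind. The cubes containing this set form a nonempty connected family, and the families of two points at distance at most $a''$ intersect. So they all lie in one connected component $\cS$ of the cubes under consideration. The cubes of $\cS$ cover $U$, and each of them meets $U$.

If a cube of $\cS$ is good, its large cluster is contained in $U$ and has a long path inside each neighboring cube. All its neighbors then belong to $\cS$. Hence
\begin{equation}\label{contour}
\text{a cube of $\cS$ with a neighbor outside $\cS$ is bad.}
\end{equation}

\begin{Lemma}\label{lem:column}
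Given $a_0>a_c$, there is $c>0$ such that the following holds for large $L$. Let $a_0\le a\le L^{9/10}$, take an admissible window, and let $D$ be a bounded box with all sides at least $L$. The probability that, for some $\Gamma$ of diameter at least $L/10$, the set $U$ stays at distance more than $b$ from the top face of $D$ is at most $|D|e^{-cL}$.
\end{Lemma}

\begin{proof}
On this event $\cS$ misses the top layer. Let $W$ be the component of its complement containing that layer, and let $\partial\cS$ be the set of cubes of $\cS$ with a neighbor in $W$. By (P3) and \eqref{contour}, $\partial\cS$ is $*$-connected and consists of bad cubes. Both $\cS$ and $W$ have diameter at least $cL/b$ in the index box. If $\partial \cS$ were contained in a cube of indices of much smaller side, the complement of that cube would be connected and would meet both $\cS$ and $W$. A path joining them there would avoid $\partial\cS$, which is impossible. Hence $|\partial\cS|\ge c'L/b$, and Lemma \ref{lem:good} applies.
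\end{proof}

\subsection{Crossing a slab along finite clusters}
For an integer $L$ take $D=[0,L]\times\R^{d-1}$. Let $E(a',a'',L)$ be the event that $D$ contains an $a''$-path $\Gamma$ of length at least $L-L^{9/10}$, with a vertex in $[0,L]\times[0,1]^{d-1}$, for which $U$ is finite. This event grows when the window is widened. Put
\[
\zeta_\eta(a):=\liminf_{L\to\infty}-\frac1L\ln\bbP\big(E(a-\eta,a+\eta,L)\big).
\]

\begin{Proposition}\label{prop:slab}
\begin{itemize}
\item[(i)] Given $a_0>a_c$, there is $c>0$ such that, for large $L$, all $a\in[a_0,L^{9/10}]$ and all admissible windows,
\[
\bbP(E(a',a'',L))\le e^{-ca^{d-1}L}.
\]
For $a\ge a_*$ the constant $c$ depends only on $d$.
\item[(ii)] For every $a>a_c$ we have $\lim_{\eta\downarrow0}\zeta_\eta(a)\ge\zeta(a)$.
\end{itemize}
\end{Proposition}

\begin{proof}
On the event $E$ the set $\cS$ is finite. Let $\partial\cS$ be the set of its cubes with a neighbor in the infinite component of its complement. As before, $\partial\cS$ is $*$-connected and consists of bad cubes. Every line of cubes in one of the directions $e_2,\dots,e_d$ that meets $\cS$ also meets $\partial\cS$. A cube is determined by the two lines through it in the directions $e_2$ and $e_3$. So, writing $\cS_i$ and $\partial \cS_i$ for the parts in layer $i$,
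\begin{equation}\label{thin}
\operatorname{diam}U\le Cb\,|\partial\cS|,\qquad|\cS_i|\le|\partial\cS_i|^2 .
\end{equation}
Moreover $\partial\cS$ has a cube within index distance $|\partial\cS|$, in direction $e_2$, of a cube meeting $[0,L]\times[0,1]^{d-1}$. By Lemma \ref{lem:good},
\begin{equation}\label{bigcontour}
\bbP\big(E\text{ occurs with }|\partial\cS|\ge n\big)\le CLe^{-c_0a^dn/2}.
\end{equation}
Since $|\partial\cS|\ge L/b$, this proves (i).

For (ii), fix $a$ and $\eps>0$. By \eqref{bigcontour} there is $M=M(a)$ such that, in a slab of any large width $\ell$, requiring $|\partial\cS|\le M\ell$ discards an event of probability at most $e^{-(\zeta(a)+1)\ell}$.

\emph{Step 1: the window $(a,a)$.} Suppose that $E(a,a,\ell)$ occurs with $|\partial\cS|\le M\ell$. By \eqref{thin} and averaging, there are integers $h_1\in[\eps\ell,2\eps\ell]$ and $h_2\in[(1-2\eps)\ell,(1-\eps)\ell]$ such that at most $M'=M'(a,\eps)$ cubes of $\cS$ come within distance $a$ of the hyperplanes at heights $h_1$ and $h_2$. The slab between these hyperplanes has a finite cluster $\mathcal C\subset U\subset\Lambda(C\ell)$ of length at least $(1-5\eps)\ell$. The part of $\mathcal C^a$ outside that slab has volume at most $CM'$. Comparing \eqref{mecke} with its version in the slab, we see that the expected number of such triples $(h_1,h_2,\mathcal C)$ is at most
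\[
C\ell^{d+2}e^{CM'}\,\fn(a,(1-5\eps)\ell).
\]
Since $\eps$ is arbitrary, $\bbP(E(a,a,\ell))\le e^{-(\zeta(a)-o(1))\ell}$.

\emph{Step 2: a narrow window in a fixed slab.} Fix a large $\ell$. If $|\partial\cS|\le M\ell$, then $U\subset\Lambda(C\ell)$. With probability tending to one as $\eta\downarrow0$, no two points near this cube are at a distance in $[a-\eta,a+\eta]$, and in that case $U$ is a finite $a$-cluster in the slab. So, for $\ell$ large and then $\eta$ small,
\begin{equation}\label{step2}
\bbP\big(E(a-\eta,a+\eta,\ell)\big)\le e^{-(\zeta(a)-\eps)\ell}.
\end{equation}

\emph{Step 3: a wide slab.} Suppose that $E(a-\eta,a+\eta,L)$ occurs with $|\partial\cS|\le ML$. The path crosses each of the $m\sim L/\ell$ slabs $\{i\ell\le y^1\le(i+1)\ell\}$ lying between heights $L^{9/10}$ and $L-L^{9/10}$. In each of them an integer translate of the event in \eqref{step2} occurs. For given translation vectors these events are independent, so it remains to count the vectors.

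Each vector is determined, up to $C$ choices, by a cube of $\cS$, and hence by two cubes of $\partial\cS$ in the same layer. List these $2m$ cubes in the order in which they are met by a traversal of a spanning tree of $\partial\cS$. Their successive distances add up to at most $2ML$, so there are at most $L^C(C\ell)^{2dm}$ such lists. Recording the slab and the direction to which each entry refers costs a further factor $C^m$. Therefore
\[
\bbP\big(E(a-\eta,a+\eta,L)\big)\le e^{-(\zeta(a)+1)L}+L^C\big(C\ell^{2d}e^{-(\zeta(a)-\eps)\ell}\big)^m .
\]
For $\ell$ large this gives $\zeta_\eta(a)\ge\zeta(a)-2\eps$.
\end{proof}

At most $C$ different $a$-clusters meet a unit cube, so $\fn(a,L)\le C\,\bbP(E(a,a,L))$ for large $L$. Part (i) then gives, for each $a_0>a_c$,
\begin{equation}\label{zetalow}
\zeta(a)\ge c(a_0)\,a^{d-1}\qquad(a\ge a_0).
\end{equation}

\subsection{Bricks}
The traps of Section \ref{sec:trap} will be assembled from the following pieces.

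\begin{Lemma}\label{lem:brick}
Let $a>a_c$ and $\eps>0$. There are arbitrarily large $\ell$ for which one can find $\eta\in(0,1)$ with $a-\eta>a_c$, and a measurable family $\mathcal B$ of finite sets with lowest point $0$, called \emph{bricks}, with the following properties. The bricks are $(a-\eta)$-connected, have bounded cardinality and have length in $[\ell,\ell+a_c/4)$. Moreover
\[
\int_{\mathcal B}e^{-|\mathcal C^{a+\eta}|}\,\mu(d\mathcal C)\ge e^{-(\zeta(a)+\eps)\ell}.
\]
\end{Lemma}

\begin{proof}
There are arbitrarily large $\ell'$ with $\fn(a,\ell')\ge e^{-(\zeta(a)+\eps/3)\ell'}$. Split $[\ell',\infty)$ into intervals $[\ell,\ell+a_c/4)$. For one of them the contribution to \eqref{mecke} is at least $e^{-(\zeta(a)+2\eps/3)\ell}$, since otherwise the sum would be too small. Now use monotone convergence as $\eta\downarrow0$ and as the bound on the cardinality tends to infinity.
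\end{proof}

\section{Estimates on the rescaled walk}\label{sec:walk}

\begin{Warning}
From now on $\theta$ is fixed, $N:=\rho^{-1/d}\ge\theta+2$ is large, and all lengths are divided by $N$. Constants $c,C$ do not depend on $N$ or on the environment, while $C_N$ may depend on $N$. Terms $o(1)$ and $o(N)$ are deterministic and refer to $N\to\infty$.
\end{Warning}

The environment now has density one, and $X_t:=\mathbb Y_t/N$ jumps at rate
\[
r(x,y)=\exp\{-N|x-y|+\theta(y^1-x^1)+u(E_x,E_y)\}\le e^{\|u\|_\infty}e^{-2|x-y|},
\]
with $r(x,x)=0$. We write $P^\om_x$ for its law when started at $x$, and $\bP$ for the average of $P^\om_0$ over the environment. Points are understood to carry their marks, and $dy$ includes the integration of the mark with respect to $\nu$. The walk is reversible, with weights $m(x):=e^{2\theta x^1}$ and conductances
\[
c(x,y):=m(x)r(x,y)=e^{-N\kappa(x,y)+u(E_x,E_y)},\qquad\kappa(x,y):=|x-y|-\frac\theta N(x^1+y^1).
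\]
Let $g(x,y)m(y)$ be the expected time spent at $y$ under $P^\om_x$. We use the following standard facts \cite[Chapter 2]{LP}. The function $g$ is symmetric, and
\[
g(x,y)=P^\om_x(\text{hit }y)\,g(y,y)\le g(x,x).
\]
The expected number of jumps from $y$ to $w$ is $g(x,y)c(y,w)$. Finally, $g(x,x)$ is the effective resistance between $x$ and infinity. It is at most the sum of the resistances $1/c$ along any infinite self-avoiding path from $x$. It is at least the inverse of the total conductance of the edges leaving any finite set that contains $x$.

The two quantities that we shall estimate are
\[
\cT_n:=\int_0^\infty\one\{X^1_t\le n\}\,dt,\qquad V(n):=\bE\big[\#\{\text{visited points of height}\le n\}\big].
\]

\subsection{The averaged law}\label{sub:ann}
Put $I_t(y):=\int_0^tr(X_{t'},y)\,dt'$. The likelihood under $P_0^\om$ of a trajectory on $[0,t]$ is the product of the rates of its jumps and of $\prod_{y\in\om}e^{-I_t(y)}$. Consequently, given the trajectory up to a stopping time $T$,
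\begin{equation}\label{thinning}
\text{the unvisited points form a Poisson process of intensity }e^{-I_T(y)}dy.
\end{equation}
Under $\bP$ the walk therefore jumps to a visited point $y$ at rate $r(X_t,y)$, and to a new point in $dy$ at rate $r(X_t,y)e^{-I_t(y)}dy$. We call a jump to a new point a \emph{discovery}. Discoveries are dominated by a Poisson process of finite total rate, so there is no explosion. The following rough bounds are proved in Appendix \ref{app}.

\begin{Lemma}\label{lem:apriori}
For $n\ge0$ we have $\bE[\cT_n]+V(n)\le C_N(1+n)^2$. The expected number of visited points of height at most $n$ outside $\Lambda(n^{10})$ is at most $C_N$.
\end{Lemma}

The next lemma says that the chance of reaching a cube depends only mildly on what the cube contains.

\begin{Lemma}\label{lem:dec}
Let $R\ge1$, let $F\ge0$ be a function of the Poisson points in $\Lambda(R)$, and let $\#$ be their number. Write $F_z$ for the translate of $F$ to $z+\Lambda(R)$. Then
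\[
\sum_{z\in\Z^d,\ z^1\le n}\bbE\big[F_z\,P^\om_0(\text{hit }z+\Lambda(R))\big]\le C(NR)^d\,\bbE[F(1+\#)]\,V(n+R).
\]
\end{Lemma}

\begin{proof}
Let $B=z+\Lambda(R)$. It suffices to bound the summand by $CN^d\,\bbE[F(1+\#)]\,\bP(\text{hit }B)$. This is clear if $0\in B$. Otherwise let $X'$ be the walk in $\om\setminus B$. Let $I'(y)=\int_0^\infty r(X'_t,y)dt$, and let $I^*$ be the supremum of $I'$ over $B$ and over the marks. Then
\[
P^\om_0(\text{hit }B)=E'\Big[1-\exp\Big\{-\sum_{y\in\om\cap B}I'(y)\Big\}\Big],
\]
where $E'$ averages over $X'$, which is independent of $\om\cap B$. The right side is at most $|\om\cap B|\,E'[1-e^{-I^*}]$. On the other hand, $I'\ge cI^*$ on a subset of $B$ of volume $cN^{-d}$, because moving $y$ by $1/N$ or changing its mark changes $r(\cdot,y)$ by a bounded factor. Hence $\bP(\text{hit }B)\ge cN^{-d}\,\bbE E'[1-e^{-I^*}]$.
\end{proof}

\subsection{Regular sites}\label{sub:reg}
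For $j\ge0$ put $s_j:=2^jN^{2/3}$ and $R_j:=s_j^6$. For $z\in\Z^d$, let $\cR_j(z)$ be the event that $z+\Lambda(3R_j)$ contains at most $R_j^{d+1}$ Poisson points, and that every ball of radius $s_j$ centered in $z+\Lambda(2R_j)$ contains at least one. Then
\begin{equation}\label{regprob}
\bbP(\cR_j(z)^c)\le e^{-cs_j^d},\qquad s_j^d\ge N^{1/3}\cdot Ns_j .
\end{equation}
We call $z$ \emph{$j$-regular} if $\cR_i(z)$ holds for all $i\ge j$. Almost surely each $z$ is $j$-regular for some $j$.

Let $z$ be $j$-regular and $y\in\om\cap(z+\Lambda(R_j))$. Choosing points close to the ray $\{y+he_1:h\geq0\}$, we obtain an infinite path from $y$ that gains at least one unit of height at each hop. Its hops are shorter than $Cs_j$ while $h\le R_j$, and shorter than $Ch^{1/6}$ afterwards. We call it the \emph{forward path} of $y$. Since $CNh^{1/6}\le\theta h$ for $h\ge N^4$, its edge at height $y^1+h$ has conductance at least $m(y)e^{\theta h-CNs_j}$. In particular the walk is transient, and
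\begin{equation}\label{crude}
m(y)\,g(y,y)\le e^{CNs_j}.
\end{equation}
The bounds on the number of points alone give, for $a\ge0$,
\begin{equation}\label{leak}
\sum_{w\in\om:\ |w-y|\ge a}r(y,w)\le R_j^C\,e^{-(N-\theta-1)a}.
\end{equation}

\subsection{Levels and clear squares}\label{sub:clear}
We abbreviate
\[
s:=s_0=N^{2/3},\qquad L:=\lfloor N^{5/6}\rfloor,\qquad R:=R_0=N^4.
\]
Thus $s\ll L^{9/10}$ and $L\ll N$. Fix $0<\eps<\min\{1,a_c\}/2$, and put $a_\pm:=a_c\pm\eps$ and $a_0:=a_c+\eps/2$. Choose $\bar a>\max\{a_*,a_c+1\}$, depending only on $d$ and $\theta$, such that the rate $ca^{d-1}$ in Proposition \ref{prop:slab}(i) is at least $4\theta$ for $a\ge\bar a$. Let $0<\eta\le\min\{\eta_0/5,\eps/4\}$. Constants may from now on depend on $\eps$ and $\eta$.

Define levels $a_k:=a_0+k\eta$, $k\ge-1$, until $\bar a+1$ is exceeded, and continue by $a_{k+1}:=\frac{11}{10}a_k$. For $k\ge0$ the window $(a_{k-1},a_{k+4})$ is admissible for $a_k$. We only use levels $a_k\le L^{9/10}$, and there are at most $C\ln N$ of them.

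The following notions are attached to a site $z$, which we take as the origin of coordinates. The \emph{front} is the set of points of $\om\cap\Lambda(R)$ of height at least $R/2$. A \emph{square} is a translate of $[0,L]^{d-1}$ by a vector of $\frac L2\Z^{d-1}$ that is contained in $[-R/2,R/2]^{d-1}$. A square $Q$ is \emph{clear} if, for every $k\ge0$ and every integer $|h|\le R/3$, each $a_{k+4}$-path in $[h,R]\times Q$ of diameter at least $L/10$ has a vertex joined to the front by an $a_{k-1}$-path in $[h,R]\times Q$. By Lemma \ref{lem:column} and independence over disjoint squares,
\begin{equation}\label{clearprob}
\begin{split}
&\bbP(\text{some square is not clear})\le N^Ce^{-cL},\\
&\bbP(\text{more than $N^2$ squares are not clear})\le e^{-N^2}.
\end{split}
\end{equation}
A \emph{piece} is a path in $\Lambda(R/4)$ with diameter in $[L/10,L/4]$. Every piece lies over some square. If a piece with hops at most $a_{k+4}$ and minimal height $h$ lies over a clear square, then
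\begin{equation}\label{piece}
\text{one of its vertices is joined to the front by an $a_{k-1}$-path above height $h-1$.}
\end{equation}

\section{The number of visited points}\label{sec:range}

\begin{Proposition}\label{prop:range}
For every $\eps>0$ and all large $N$, $\ \limsup_{n}V(n)/n\le e^{3\eps N}$.
\end{Proposition}

\begin{proof}
We may assume that $\eps$ is as in Subsection \ref{sub:clear}. Call $z$ \emph{typical} if it is $0$-regular, all its squares are clear, and $z+\Lambda(R)$ contains no $a_-$-path of diameter at least $L/10$. Call $x\in\om$ typical if $x\in z+[0,1)^d$ with $z$ typical. We ignore the sites $z\in\Lambda(3R)$, which contribute at most $C_N$ by Lemma \ref{lem:apriori}.

\emph{Step 1: a Hardy inequality.} Let $x$ be typical, and let $\hat a$ be the least level at which its cluster has diameter at least $L/10$. Then $a_-<\hat a\le Cs$. The set of points joined to $x$ by hops strictly shorter than $\hat a$ has diameter less than $L/10$. By \eqref{leak},
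\begin{equation}\label{pond}
1/g(x,x)\le m(x)\,e^{-N\hat a+o(N)}.
\end{equation}
There is a piece starting at $x$ with hops at most $\hat a$. Apply \eqref{piece} with $a_k\le\hat a<a_{k+1}$, or with $k=0$ if $\hat a<a_0$. It shows that $x$ is joined to the front, above height $x^1-L$, by hops at most $\max\{\hat a,a_+\}\le\hat a+2\eps$. Continuing along a forward path and erasing loops, we get an infinite path $\gamma$ from $x$ with
\[
\sum_{e\in\gamma}\frac{(1+\operatorname{dist}(z,e))^{d+1}}{c(e)}\le\frac{e^{N(\hat a+2\eps)+o(N)}}{m(x)} .
\]
Let $\varphi$ have finite support, and put $\cE(\varphi):=\sum_ec(e)(\nabla_e\varphi)^2$, the sum being over unordered pairs. The Cauchy--Schwarz inequality along $\gamma$ and \eqref{pond} give
\[
\frac{\varphi(x)^2}{g(x,x)}\le e^{2\eps N+o(N)}\sum_e(1+\operatorname{dist}(z,e))^{-d-1}c(e)(\nabla_e\varphi)^2,
\]
where the distance is measured to the nearest endpoint of $e$. Each typical site carries at most $N^C$ points. Therefore
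\begin{equation}\label{hardy}
\sum_{x\text{ typical}}\frac{\varphi(x)^2}{g(x,x)}\le e^{2\eps N+o(N)}\,\cE(\varphi).
\end{equation}

\emph{Step 2: typical points.} Let $\delta=e^{-3\theta n}$, and let $f$ be the Green function $g(0,\cdot)$ of the walk killed outside a large finite set. Put $\varphi=(\sqrt f-\sqrt\delta)_+$ and $\psi=\ln^+(f/\delta)$. By Cauchy--Schwarz, $(\nabla_e\varphi)^2\le\frac14\nabla_ef\,\nabla_e\psi$. Summing by parts, we get
\[
\cE(\varphi)\le\tfrac14\psi(0)\le\tfrac14\big(3\theta n+\ln^+g(0,0)\big).
\]
Here $\bbE\ln^+g(0,0)\le C_N$ by \eqref{regprob} and \eqref{crude}. Recall that $P^\om_0(\text{hit }x)=g(0,x)/g(x,x)$, and let the finite set increase to $\om$. By \eqref{hardy}, the typical points with $g(0,x)>4\delta$ contribute at most $e^{2\eps N+o(N)}n+C_N$ to $V(n)$.

By \eqref{pond}, a typical point of height at most $n$ with $g(0,x)\le4\delta$ is hit with probability at most $C_N\delta e^{2\theta n}$. Such points in $\Lambda(n^{10})$ contribute at most $C_N$. So do the points outside $\Lambda(n^{10})$, by Lemma \ref{lem:apriori}.

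\emph{Step 3: the other points.} If $z$ is not typical, then either some $\cR_j(z)$ fails, or an event depending on $z+\Lambda(3R)$ and of probability at most $N^Ce^{-cL}$ occurs; see (P1) and \eqref{clearprob}. Apply Lemma \ref{lem:dec} to the indicator of each of these events, multiplied by the number of points in $z+[0,1)^d$. Together with Step 2 this gives, for $n\geq1$,
\[
V(n)\le An+C_N+\sum_{j\ge0}\delta_jV(n+3R_j),
\]
where $A=e^{2\eps N+o(N)}$ and $\sum_j\delta_j(1+3R_j)^2\le\frac12$ for large $N$. For $\beta>0$ and $n_0\ge1$, the number $M=\sup_{n\ge n_0}V(n)/(n+\beta n^2)$ is finite by Lemma \ref{lem:apriori}. The last inequality shows that $M\le A+C_N/n_0+M/2$. Letting $\beta\downarrow0$ and then $n_0\to\infty$, we get $\limsup_n V(n)/n\le2A$.
\end{proof}

\section{The time spent below a given height}\label{sec:time}

\begin{Proposition}\label{prop:time}
For every $\eps'>0$ and all large $N$,
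\[
\limsup_{n\to\infty}\frac{\bE[\cT_n]}n\le e^{N(\Phi(\theta)+\eps')}.
\]
\end{Proposition}

\subsection{The cost of a level}
Keep the notation of Subsection \ref{sub:clear}. Put
\[
\zeta_k:=\begin{cases}(1-\eps)\min\{\zeta_{4\eta}(a_k),4\theta\}&\text{if }a_k<\bar a,\\ 2\theta&\text{if }a_k\ge\bar a,\end{cases}
\qquad
\Psi:=\sum_{k\ge0}(a_{k+1}-a_k)\Big(1-\frac{\zeta_k}{2\theta}\Big)_+ .
\]
By Proposition \ref{prop:slab}(i), $c_1:=\min_k\zeta_k$ lies in $(0,2\theta]$. If $a_k<\bar a$ and $a\in[a_k,a_{k+1}]$, then $\zeta_{4\eta}(a_k)\ge\zeta_{5\eta}(a)$. Hence
\[
\Psi\le\int_{a_0}^{\bar a+1}\Big(1-(1-\eps)\frac{\zeta_{5\eta}(a)}{2\theta}\Big)_+da .
\]
By Proposition \ref{prop:slab}(ii) and dominated convergence, we can fix $\eta$ so small that
\begin{equation}\label{psi}
\Psi\le\Phi(\theta)-a_c+(\bar a+2)\eps .
\end{equation}

Take a site $z$ as the origin of coordinates. For $2\le i\le R/(8L)$, \emph{slab $i$} is the set $\{-iL<y^1\le-(i-1)L\}$. Let $E_{k,i}$ be the event that it contains an $a_{k+4}$-path in $\Lambda(R/8)$, of length at least $L-L^{9/10}$, such that the $a_{k-1}$-clusters in the slab of all its vertices are contained in $\Lambda(R/4)$. Set
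\[
Z:=\prod_i\Big(1+\sum_ke^{\zeta_kL}\,\one_{E_{k,i}}\Big).
\]
This is a function of the points in $\Lambda(R)$, and its factors are independent. The event $E_{k,i}$ is covered by $N^C$ translates of $E(a_{k-1},a_{k+4},L)$. By the choice of $\zeta_k$, we have $e^{\zeta_kL}\bbP(E_{k,i})\le N^Ce^{-cL}$ for large $N$. Thus
\begin{equation}\label{EZ}
\bbE[Z]\le2 .
\end{equation}

\subsection{The occupation time of a point}
The following deterministic estimate is the main step of the paper.

\begin{Lemma}\label{lem:local}
Suppose that $z$ is $0$-regular and that at most $N^2$ of its squares are not clear. Let $B=z+\Lambda(3R)$, and let $o\in\om\setminus B$. Then, for $x\in\om\cap(z+[0,1)^d)$,
\[
m(x)\,g(o,x)\le P^\om_o(\text{hit }B)\;Z\,e^{N(a_++\Psi)+o(N)} .
\]
\end{Lemma}

\begin{proof}
Take $z$ as the origin. Put $f=g(o,\cdot)$ and $p=P^\om_o(\text{hit }B)$. The function $f$ is bounded and harmonic on $\om\cap B$, where it satisfies $f(y)\le p\,g(y,y)$.

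\emph{Step 1: escape levels.} For $y\in\om\cap\Lambda(R/4)$, let $K(y)$ be the minimum, over the paths in $\Lambda(R)$ from $y$ to the front, of the largest value of $\kappa$ on their edges. Put
\[
H(y):=K(y)+2\theta y^1/N .
\]
The first edge of any path shows that $H(y)\ge0$, and the forward path shows that $H(y)\le Cs$. An optimal path has at most $N^C$ edges. By \eqref{crude}, its endpoint has resistance at most $e^{CNs-\theta R}$ to infinity, which is less than $e^{-\theta R/2}\le e^{NK(y)}$. So
\begin{equation}\label{gK}
g(y,y)\le N^Ce^{NK(y)},\qquad\text{that is,}\qquad m(y)g(y,y)\le N^Ce^{NH(y)}.
\end{equation}

In this proof $X_0,X_1,\dots$ denotes the jump chain started at $x$. Let $\tau$ be the first $n$ such that $X_n\notin\Lambda(R/8)$ or $H(X_n)\le a_+$. Then $f(x)=E^\om_x[f(X_\tau)]$.

We first remove the jumps out of $\Lambda(R)$. Their contribution to $m(x)f(x)$ is at most
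\[
m(x)g(x,x)\sum_{w\in\Lambda(R/8)}\ \sum_{y\notin\Lambda(R)}c(w,y)f(y).
\]
Given $w$ and $y$, there is $w'\in\om\cap\Lambda(R)$ within distance $s$ of the point of the segment $[w,y]$ at distance $R/2$ from $w$. It satisfies $c(w,y)\le e^{-NR/4}c(w',y)$. By harmonicity, \eqref{crude} and \eqref{leak},
\[
\sum_yc(w',y)f(y)=f(w')\sum_yc(w',y)\le p\,e^{CNs}.
\]
The contribution is therefore at most $p\,e^{CNs-NR/4}\le p$. It remains to prove that
\begin{equation}\label{goal}
E^\om_x\big[m(x)\,g(X_\tau,X_\tau);\,X_\tau\in\Lambda(R)\big]\le Z\,e^{N(a_++\Psi)+o(N)} .
\end{equation}
If $\tau=0$ this is \eqref{gK}, so we assume that $\tau>0$.

\emph{Step 2: costly jumps.} Put $K_0=K(x)$. For $n<\tau$ let
\[
\Delta_n:=\kappa(X_n,X_{n+1})-K_n,
\]
and call jump $n$ \emph{costly} if $\Delta_n>\eta$. If $n+1<\tau$, put $K_{n+1}=K(X_{n+1})$ after a costly jump, and $K_{n+1}=\min\{K_n,K(X_{n+1})\}$ otherwise. Since $K(w)\le\max\{K(y),\kappa(y,w)\}$, induction shows that
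\begin{equation}\label{inv}
K_n\le K(X_n)\le K_n+\eta .
\end{equation}
For the same reason $K_n$ increases only at costly jumps, and then by at most $\Delta_n$. Also $(1-\theta/N)|X_{n+1}-X_n|\le H(X_n)+\Delta_n$. So a jump has size at most $Cs+2\Delta_n$ if it is costly, and at most $Cs$ if it is not.

Let $\cD$ be the sum of $\Delta_n$ over the costly jumps $n<\tau$ that land in $\Lambda(R)$. There are at most $\cD/\eta$ such jumps. We claim that
\begin{equation}\label{cost}
E^\om_x\big[e^{(N-\sqrt N)\cD}\big]\le2 .
\end{equation}
At the first costly jump, $K_n=K(y)$ for a point $y$ already visited. By \eqref{gK}, the probability of visiting $y$ and later jumping from $w$ to $w'$ is at most
\[
g(y,y)\,c(w,w')\le N^Ce^{-N(\kappa(w,w')-K(y))}.
\]
There are at most $N^C$ triples $(y,w,w')$. Hence the expectation of $e^{(N-\sqrt N)\Delta_n}$ at the first costly jump, on the event that this jump exists and lands in $\Lambda(R)$, is at most $N^Ce^{-\eta\sqrt N}\le\frac12$. This holds for every starting point, and the construction restarts after each costly jump. Summing a geometric series gives \eqref{cost}.

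\emph{Step 3: backtracking.} Assume from now on that $X_\tau\in\Lambda(R)$. For $n<\tau$ put
\[
h_n:=\min_{n'\le n}X_{n'}^1,\qquad H_n:=K_n+2\theta h_n/N .
\]
Like $K_n$, the sequence $H_n$ increases only at costly jumps, by at most $\Delta_n$. By \eqref{inv} we have $H_n\le H(X_n)\le Cs$, and $H_n>a_+-\eta\ge a_0$ whenever $X_n^1=h_n$. The \emph{type} of $H_n$ is $k$ if $H_n\in[a_k,a_{k+1})$ with $k\geq0$, and $-1$ if $H_n<a_0$. It starts below $C\ln N$, and a costly jump raises it by at most $2\Delta_n/\eta$. So it changes at most $C(\ln N+\cD)$ times.

Let $\sigma_i$ be the first $n$ with $h_n\le-iL$. Slab $i$ is \emph{crossed} if $\sigma_i<\tau$. A crossed slab is \emph{clean of type $k$} if no jump $n\in[\sigma_{i-1}-1,\sigma_i)$ is costly and $H_n$ has type $k$ for all $n\in[\sigma_{i-1},\sigma_i]$. Necessarily $k\ge0$. A costly jump spoils at most $2+(Cs+2\Delta_n)/L$ slabs, and any other change of type spoils at most two. If $n_k$ denotes the number of clean slabs of type $k$, it follows that
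\begin{equation}\label{depth}
x^1-X^1_\tau\le L\sum_kn_k+CL(\ln N+\cD).
\end{equation}

Across a clean slab, $H_n$ decreases by at least $2\theta(L-Cs)/N$. Let $\cD_k$ be the total increase of $H_n$ inside $[a_k,a_{k+1}]$. The total decrease inside this interval is at most its length plus $\cD_k$. Therefore
\begin{equation}\label{sweep}
2\theta Ln_k\le(1+o(1))\,N\,(a_{k+1}-a_k+\cD_k),\qquad\sum_k\cD_k\le\cD .
\end{equation}

We now show that $E_{k,i}$ occurs if slab $i$ is clean of type $k$. Let $\Gamma$ be the last stretch of the trajectory inside the slab before time $\sigma_i$. Its length is at least $L-2Cs\ge L-L^{9/10}$. Its hops are at most $H_n+\eta+2\theta L/N\le a_{k+4}$, and its vertices satisfy $H(X_n)\ge H_n\ge a_k$. Suppose that the $a_{k-1}$-cluster in the slab of a vertex $y$ of $\Gamma$ is not contained in $\Lambda(R/4)$. Then it contains a path from $y$ inside $\Lambda(R/4)$ that travels a transverse distance $R/9$. This path contains $cR/L\gg N^2$ pieces lying over distinct squares, and one of these squares is clear. By \eqref{piece}, $y$ is joined to the front by an $a_{k-1}$-path above height $-iL-1$. So $H(y)\le a_{k-1}+2\theta(L+1)/N<a_k$, a contradiction.

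It follows that $\exp\{L\sum_k\zeta_kn_k\}\le Z$. We write $2\theta Ln_k=\zeta_kLn_k+(1-\zeta_k/2\theta)\,2\theta Ln_k$ and use \eqref{depth} and \eqref{sweep}. Since $L\ln N=o(N)$, the result is
\begin{equation}\label{back}
e^{2\theta(x^1-X^1_\tau)}\le Z\exp\Big\{N\Psi+o(N)+\Big(1-\frac{c_1}{2\theta}+o(1)\Big)N\cD\Big\}.
\end{equation}

\emph{Step 4: leaving the cube.} We claim that, if $X_\tau\notin\Lambda(R/8)$ and $X^1_\tau\le R/8$, then $\cD\ge N$. Suppose that $\cD<N$. Then every jump has size at most $3N$. At the times when $X_n^1=h_n$ we have
\[
0\le H_n\le Cs+\cD+2\theta(h_n-x^1)/N.
\]
So the walk stays above height $-CN^2$, and it must leave the cube through a side.

For $1\le i\le R/(30L)$, consider the trajectory from the first time it has advanced by $3iL$ towards that side, until its diameter reaches $L/10$. Costly jumps, including the jump that opens such a stretch, affect at most $CN$ values of $i$. The other stretches are pieces, disjoint in time and lying over distinct squares. The total decrease of $K_n$ is at most $\cD+Cs+CR/N\le CN^3$, so $K_n$ decreases by $\eta$ or more on at most $CN^3$ of them. Since $R/L\gg N^3$, some piece lies over a clear square, has no costly jump, and sees $K_n$ decrease by less than $\eta$.

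Let the minimum of $H$ on this piece belong to $[a_k,a_{k+1})$. By \eqref{inv}, the hops of the piece are at most $a_{k+1}+2\eta+\theta L/N\le a_{k+4}$. By \eqref{piece}, one of its vertices has $H\le a_{k-1}+\theta L/N<a_k$. This contradiction proves the claim.

\emph{Step 5: conclusion.} If $X^1_\tau>R/8$, then $m(x)g(X_\tau,X_\tau)\le e^{CNs-\theta R/4}\le1$ by \eqref{crude}. If $X_\tau\in\Lambda(R/8)$, then $m(X_\tau)g(X_\tau,X_\tau)\le N^Ce^{Na_+}$ by \eqref{gK}. In the remaining case, $m(X_\tau)g(X_\tau,X_\tau)\le e^{CNs}\le e^{o(N)\cD}$ by \eqref{crude} and Step 4. Together with \eqref{back}, this gives in all cases, for large $N$,
\[
m(x)\,g(X_\tau,X_\tau)\le Z\,e^{N(a_++\Psi)+o(N)}\,e^{(N-\sqrt N)\cD}.
\]
Now \eqref{goal} follows from \eqref{cost}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:time}]
We have $\bE[\cT_n]=\bbE\sum_{x^1\le n}m(x)g(0,x)$. We group the points according to the site $z$ with $x\in z+[0,1)^d$. The sites in $\Lambda(3R)$ contribute at most $C_N$. By Lemma \ref{lem:local}, Lemma \ref{lem:dec} with $F=Z\one_{\cR_0}$, and \eqref{EZ}, the other sites that satisfy the hypotheses of Lemma \ref{lem:local} contribute at most
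\[
e^{N(a_++\Psi)+o(N)}\,V(n+3R).
\]
For the remaining sites we use $m(x)g(0,x)=P^\om_0(\text{hit }x)\,m(x)g(x,x)$, together with \eqref{crude} and Lemma \ref{lem:dec}. By \eqref{clearprob}, the $0$-regular sites with too many squares that are not clear contribute at most $e^{CNs-N^2/2}V(n+3R)$. If $j\ge1$ is the least index for which $z$ is $j$-regular, then $\cR_{j-1}(z)$ fails. By \eqref{regprob}, such sites contribute at most $e^{CNs_j-cs_j^d}V(n+3R_j)\le e^{-s_j}V(n+3R_j)$.

Proposition \ref{prop:range} gives $V(n)\le2e^{3\eps N}n+C_N$. We conclude by \eqref{psi}, taking $\eps$ small in terms of $\eps'$.
\end{proof}

\section{Proof of Theorem \ref{teo1}: existence of the velocity and lower bound}\label{sec:lln}

In this section $N$ is fixed and so large that $\bE[\cT_n]+V(n)\le C_N(1+n)$. We prove that, for some constant $w\in(0,\infty)$,
\begin{equation}\label{lln}
X_t/t\to we_1\quad\text{and}\quad\cT_n/n\to1/w\qquad\bP\text{-a.s.}
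\end{equation}
This is Theorem \ref{teo1}(i), with $v=Nw$. By Fatou's lemma and Proposition \ref{prop:time}, it also gives $\liminf_NN^{-1}\ln v\ge-\Phi(\theta)$.

\subsection{Copies and alarms}
We construct $\bP$ from the mark of the origin and two independent Poisson processes, following Subsection \ref{sub:ann}. The first has atoms $(t,\delta,E,\xi)\in\R_+\times\R^d\times\R\times\R_+$, with intensity $dt\,d\delta\,\nu(dE)\,d\xi$. Such an atom proposes the new point $y=X_{t-}+\delta$ with mark $E$, and the proposal is accepted if $\xi\le r(X_{t-},y)e^{-I_t(y)}$. The second has atoms $(t,\xi)\in\R_+^2$, with Lebesgue intensity. The visited points $y$, the most recently discovered first, are given consecutive intervals of lengths $r(X_{t-},y)$ starting from $0$. The walk jumps to the point whose interval contains $\xi$, if there is one.

For a discovery time $T$ put
\[
A(T):=\sum_{y\text{ visited before }T}e^{-(X_T^1-y^1)}+\int_0^Te^{-(X^1_T-X^1_t)}dt .
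\]
Fix a large $A_0$ and put $B:=2e^{\|u\|_\infty}(A_0+2)$. We call $T$ a \emph{candidate} if $X^1_T$ exceeds all earlier heights by at least $1$, if $A(T)\le A_0+2$, and if its atom satisfies
\begin{equation}\label{neutral}
\xi\le\exp\{-N|\delta|+\theta\delta^1-\|u\|_\infty-B\}.
\end{equation}
For a candidate $T$, and for $y$ with $y^1\ge X^1_T$,
\begin{equation}\label{envelope}
I_T(y)\le\tfrac B2e^{-(y^1-X^1_T)},\qquad\sum_{y'\text{ visited before }T}r(y,y')\le\tfrac B2e^{-(y^1-X^1_T)} .
\end{equation}
In particular, a proposal meeting the three conditions is accepted whatever its mark. So the mark of $X_T$ has law $\nu$ and is independent of the past.

Let $T$ be $0$ or a candidate. Its \emph{copy} $X'$ is the process built from the atoms after time $T$, started at $X_T$ with no memory of the past. Let $I'_t$ be its function $I_t$, and let $\Sigma'_t$ be its total jump rate to the points that it has visited. The copy \emph{rings} the first time one of the following happens:
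\begin{itemize}
\item[(a)] it jumps below height $X^1_T$;
\item[(b)] it accepts a proposal $y$ with $\xi>r(X'_{t-},y)\exp\{-I'_t(y)-Be^{-(y^1-X_T^1)}\}$;
\item[(c)] the second process has an atom with $0<\xi-\Sigma'_{t-}\le Be^{-((X'_{t-})^1-X^1_T)}$.
\end{itemize}

\begin{Lemma}\label{lem:nest}
Let $T$ be a candidate. The walk coincides with the copy of $T$ until that copy rings. Let $T'<T$ be $0$ or a candidate whose copy has not rung before time $T$. Then the copy of $T'$ does not ring at time $T$, nor later as long as the copy of $T$ has not rung.
\end{Lemma}

\begin{proof}
While the walk and the copy of $T$ agree, they can separate in two ways. The copy may accept a proposal that the walk rejects, or the walk may jump to a point visited before $T$. By \eqref{envelope}, either event triggers (a), (b) or (c).

The past of the copy of $T'$ at time $T$ is part of the past of the walk, so it satisfies \eqref{envelope} too. Moreover $Be^{-(y^1-X^1_{T'})}\le\frac B2e^{-(y^1-X^1_T)}$. By \eqref{neutral}, there is therefore no alarm at time $T$. After time $T$, the values of $\xi$ that trigger (b) or (c) for $T'$ trigger an alarm for $T$, and (a) for $T'$ implies (a) for $T$.
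\end{proof}

Let $G$ be the event that the copy of $0$, which is the walk itself, never rings. Given the trajectory, $G$ has probability
\[
\one\{\inf_tX^1_t\ge0\}\exp\Big\{-B\sum_{y\text{ discovered}}e^{-y^1}-B\int_0^\infty e^{-X^1_t}dt\Big\}.
\]
On the event in the indicator the exponent is a.s.\ finite, since $V(n)$ and $\bE[\cT_n]$ grow at most linearly.

This event has positive probability. Indeed, the walk visits finitely many points of nonpositive height, so it visits a lowest one. Hence, almost surely, $\om$ contains a point $y$ with $P^\om_y(\inf_t X^1_t\ge y^1)>0$. If $\bP(\inf_tX^1_t\ge0)$ were zero, then by the Mecke formula a stationary Poisson process would a.s.\ have no such point. By the same formula and translation invariance, this would remain true after adding the origin. Thus $\bP(G)>0$.

\subsection{Regeneration}
For an integer $h\geq1$, let $\tau_h$ be the first time at which $X^1_t>h$. Call $h$ \emph{favorable} if $A(\tau_h)\le A_0$ and $X^1_{\tau_h}\le h+A_0$. We have $\bE\sum_{h\le n}A(\tau_h)\le2(V(n)+\bE[\cT_n])$. A discovery of size $\ell$ serves as $\tau_h$ for at most $\ell+1$ values of $h$, and so the expected number of $h\le n$ with $X^1_{\tau_h}>h+A_0$ is at most $Ce^{-A_0}\bE[\cT_n]$. Given $\beta\in(0,\frac12)$, we can therefore choose $A_0$ such that, for every large $n$, with probability at least $1-\beta$ at least half of the $h\le n$ are favorable.

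At a favorable $\tau_h$ the total jump rate of the walk is bounded. With conditional probability at least $c>0$, the next jump then occurs within one unit of time, gains a height between $1$ and $2$, and is a candidate. Here $c$ may depend on $N$ and $A_0$. We draw two conclusions. The expected number of candidates below height $n$ is at least $c'n$ for large $n$. Also, with probability at least $1-\beta$ there are infinitely many candidates.

Let $\sigma$ be the first candidate whose copy never rings. Each candidate has this property with conditional probability $\bP(G)$, and a failure is seen in finite time. Hence $\bP(\sigma<\infty)\ge1-\beta$.

By Lemma \ref{lem:nest}, a candidate $T$ equals $\sigma$ if and only if the copies of all earlier candidates have rung before $T$ and its own copy never rings. In that case $G$ occurs if and only if the copy of $0$ has not rung before $T$. Apart from the condition on the copy of $T$, all these events are determined by the past. Therefore, under both $\bP$ and $\bP(\cdot\,|\,G)$, and given $\sigma<\infty$, the mark of $X_\sigma$ and the shifted atoms have law $\bP(\cdot\,|\,G)$ and are independent of the trajectory up to $\sigma$, that mark excluded. Applying the definition of $\sigma$ repeatedly to the shifted process, we obtain times $\sigma=\sigma_1<\sigma_2<\cdots$ that cut the trajectory after $\sigma_1$ into i.i.d.\ blocks.

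A candidate for the walk is also a candidate for the process restarted at any earlier $\sigma_i$, since $A(T)$ can only decrease. So every candidate whose copy never rings is one of the $\sigma_i$, and the expected number of $i$ with $X^1_{\sigma_i}\le n$ is at least $c'\,\bP(G)\,n$. By the renewal theorem the blocks are a.s.\ finite, and their height has finite mean.

If $X^1_{\sigma_i}\le n<X^1_{\sigma_{i+1}}$, then $\sigma_i\le\cT_n\le\sigma_{i+1}$. Fatou's lemma now shows that the duration of a block has finite mean. The total size of the discoveries made from heights at most $n$ has expectation at most $C\,\bE[\cT_n]$. In the same way, the total size of the discoveries in a block has finite mean, and it bounds the displacement within the block. The strong law of large numbers gives, on $\{\sigma<\infty\}$, deterministic limits for $X_t/t$ and $\cT_n/n$. The first coordinate of the former is positive, and the latter is its inverse.

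These limits do not depend on $\beta$, since two events of probability more than $\frac12$ intersect. Letting $\beta\downarrow0$, we see that they hold almost surely. The transverse components vanish by reflection symmetry, and \eqref{lln} is proved.

\section{Proof of Theorem \ref{teo1}: upper bound on the velocity}\label{sec:trap}

Fix $\eps>0$ so small that $a_--4\theta\eps>\frac23a_c$, where $a_-=a_c-\eps$. In this section the constants in $O(\eps)$ depend only on $d$ and $\theta$.

\subsection{The trap}
The function $(1-\zeta/2\theta)_+$ has bounded support by \eqref{zetalow}. For each $\alpha$ with $\zeta(\alpha)<2\theta$, choose bricks by Lemma \ref{lem:brick}, with parameters $\eta(\alpha)$ and $\ell(\alpha)\ge\eps^{-2}$. By the Lebesgue differentiation theorem and the Vitali covering theorem, there are finitely many disjoint intervals $[\alpha_k,\alpha_k+\delta_k]$, listed in increasing order, with $\zeta(\alpha_k)<2\theta$, $\delta_k\le\eta_k:=\eta(\alpha_k)$ and
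\begin{equation}\label{vitali}
\sum_k\delta_k\Big(1-\frac{\zeta(\alpha_k)}{2\theta}\Big)\ge\Phi(\theta)-a_c-O(\eps).
\end{equation}
The family may be empty. Put $\ell_k:=\ell(\alpha_k)$ and
\[
m_k:=\Big\lfloor\frac{\delta_kN}{2\theta(\ell_k+a_c)}\Big\rfloor .
\]
Let $h_*$ be a constant larger than $\Phi(\theta)+4$ and than all the $\alpha_k+1$.

A \emph{trap} $P$ at the point $z$ is a finite set built as follows. It begins with a \emph{chain}, which has one point in each ball of radius $1/N$ around $z+i\frac{a_c}3e_1$, $1\le i\le\lceil3h_*/a_c\rceil$. Then come $m_1$ translated bricks of the family of $\alpha_1$, which form \emph{section} $1$, then $m_2$ bricks of the family of $\alpha_2$, and so on. The lowest point of each brick lies within distance $a_c/12$ of $y+\frac{a_c}3e_1$, where $y$ is the highest point placed before it. The highest point $x$ of $P$ is its \emph{tip}. The trap has at most $CN$ points. Section $k$ gains a height between $m_k\ell_k$ and $\delta_kN/2\theta$.

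Let $\cN(P)$ be the union of the balls of the chain and of the $(\alpha_k+\eta_k)$-neighborhoods of the bricks of section $k$, over all $k$. It lies above $z$. We say that $P$ is \emph{realized} if $\om\cap\cN(P)=P$.

At most one trap at $z$ is realized. Indeed, two realized traps have the same chain. Suppose that they agree up to a certain brick, with highest point $y$, and that the next brick belongs to section $k$. The lowest points of the two next bricks lie in the same ball of radius $a_c/12$. Each trap contains all points of $\om$ within distance $\alpha_k$ of its own points above $y$. By connectedness, each of the two bricks is therefore contained in the other trap. They then have the same lowest point, and they coincide because their lengths lie in $[\ell_k,\ell_k+a_c/4)$ while the following brick starts at least $a_c/4$ higher.

Let $dP$ denote Lebesgue measure on traps, with $\mu$ used for the bricks. Volume is subadditive, so Lemma \ref{lem:brick} gives
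\begin{equation}\label{weight}
\int e^{-|\cN(P)|}\,dP\ge N^{-C}\exp\Big\{-\sum_km_k\ell_k\big(\zeta(\alpha_k)+O(\eps)\big)\Big\}.
\end{equation}

\subsection{The time spent in the trap}
Call $z\in\om$ \emph{quiet} if the site $\bar z$ with $z\in\bar z+[0,1)^d$ satisfies the bounds on the number of points in all the events $\cR_j(\bar z)$, and if $\bar z+\Lambda(R)$ contains no $a_-$-path of diameter at least $\eps N$. Put $\om_P:=(\om\setminus\cN(P))\cup P$.

\begin{Lemma}\label{lem:trap}
There is a constant $M=M(N)$ with the following property. Let $z$ be quiet in $\om$, let $P$ be a trap at $z$, and let $Y$ be the time spent at its tip. Then
\[
E^{\om_P}_z[Y\wedge M]\ge\exp\Big\{2\theta\sum_km_k\ell_k+N(a_--4\theta\eps)-o(N)\Big\}.
\]
\end{Lemma}

\begin{proof}
Normalize so that $m(z)=1$. The bound \eqref{leak} holds in $\om_P$ with $j=0$. Let $T_0$ consist of $z$, the chain, and the $a_-$-clusters of $\om\setminus\cN(P)$ that come within distance $a_-$ of them. Then $T_0\subset z+\Lambda(2\eps N)$. Put $T=T_0\cup P$. Kill the walk when it leaves $T$, and also at rate $e^{-Na_c}$ while it is at $z$. Let $g_T$ be the resulting Green function.

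The edges from $T_0$ to the complement of $T$ are longer than $a_-$. Their total conductance is at most $N^Ce^{-N(a_--4\theta\eps)}$. Next let $y$ belong to section $k$. The edges from $y$ to the complement of $P$ have total conductance
\begin{equation}\label{yleak}
c(y,P^c)\le N^C\,m(y)\,e^{-N(\alpha_k+\eta_k)} .
\end{equation}
If $y'$ belongs to section $k'\le k$, then
\begin{equation}\label{yweight}
\frac{m(y)}{m(y')}\le e^{N(\delta_{k'}+\dots+\delta_k)}\le e^{N(\alpha_k+\eta_k-\alpha_{k'})} .
\end{equation}
Taking $k'=1$, we see that $c(y,P^c)\le N^Ce^{-Na_c}$. Adding up all the conductances to the killed state, we obtain
\begin{equation}\label{gzz}
g_T(z,z)\ge N^{-C}e^{N(a_--4\theta\eps)} .
\end{equation}

The point $y$ is joined to the chain by a path in $P$ through the sections $k'\le k$. An edge of this path at a point $y'$ of section $k'$ has resistance at most $Ce^{N(\alpha_{k'}-\eta_{k'})}/m(y')$. By \eqref{yleak} and \eqref{yweight}, the product of $c(y,P^c)$ and the resistance of the path is at most $N^Ce^{-N\min_{k'}\eta_{k'}}$. This product bounds the expected number of jumps from $y$ out of $P$ before the chain is hit. Summing over $y$, we see that the walk started at the tip $x$ reaches the chain before leaving $P$ with probability at least $\frac12$.

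For $y$ in the chain, $g_T(z,z)-g_T(z,y)$ is at most the resistance between $y$ and $z$. That resistance is at most $Ce^{Na_c/2}\le\frac12g_T(z,z)$. Since $g_T(z,\cdot)$ is nonnegative and harmonic on the bricks, we conclude that $g_T(z,x)\ge\frac14g_T(z,z)$.

The time $Y'\leq Y$ spent at $x$ by the killed walk has mean $m(x)g_T(z,x)$. Given that it is positive, it is exponential with mean $m(x)g_T(x,x)$. Following $P$ down to $z$ and using the killing there, we see that this mean is at most $M:=e^{CN}$. Hence $E[Y'\wedge M]\ge\frac12E[Y']$. It remains to use \eqref{gzz} and $m(x)\ge\exp\{2\theta\sum_km_k\ell_k\}$.
\end{proof}

\subsection{Planting the trap}
Let $h$ run over the positive multiples of $\lceil N^2\rceil$, and let $Y_h$ be the total time spent at heights in $(h,h+N^2]$. Put $z=X_{\tau_h}$ and $I=I_{\tau_h}$. Let $G_h$ be the event that
\begin{itemize}
\item[(1)] $z^1\le h+N$;
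\item[(2)] $I(z)\le3$;
\item[(3)] $J_h:=\int_0^{\tau_h}e^{-(h-X^1_t)}dt\le e^{(\Phi(\theta)+2)N}$;
\item[(4)] $z$ is quiet.
\end{itemize}
For $N$ large, and then $n$ large, the average of $\bP(G_h)$ over $h\le n$ is at least $\frac12$. To see this we go through the conditions, using $\bE[\cT_n]\le e^{(\Phi(\theta)+1)N}n$.

Discoveries of size more than $N$ have rate at most $e^{-N^2/2}$, even when weighted by their size. So (1) fails for at most $e^{-N}n$ values of $h$ on average. Under $P^\om_0$, the sum of $I(y)$ over the points above height $h$ is a standard exponential variable, so (2) fails with probability at most $e^{-3}$. Since $\sum_{h\le n}J_h\le2\cT_n$, condition (3) fails for at most $2e^{-N}n$ values of $h$ on average. Finally, under (1) different values of $h$ give different points $z$. By (P1), \eqref{regprob}, Lemma \ref{lem:dec} and Proposition \ref{prop:range}, the expected number of visited points of height at most $n+N$ that are not quiet is at most $e^{-cN}n$. All these counts are negligible compared with $n/N^2$.

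On $G_h$, every trap $P$ at $z$ satisfies
\begin{equation}\label{hazard}
\sum_{y\in P}I(y)\le C .
\end{equation}
Indeed, before time $\tau_h$ the walk is below $z$. It is then farther from the centers of the balls of the chain than from $z$, so $I(y)\le CI(z)$ for the boundedly many points of the chain. The points of the bricks lie above height $h+h_*$, and for them $I(y)\le Ce^{-(N-\theta)h_*}J_h\le Ce^{-N}$.

Let $\cF_h$ be generated by the trajectory up to $\tau_h$ and by the points of height at most $h$. By \eqref{thinning}, given $\cF_h$, the points above height $h$ other than $z$ form a Poisson process of intensity $e^{-I(y)}dy\le dy$. Under (1), the tip of a trap at $z$ has height in $(h,h+N^2]$. Since at most one trap is realized, the Mecke formula gives on the event (1)
\[
\bE[Y_h\wedge M\,|\,\cF_h]\ge\int e^{-|\cN(P)|-\sum_{y\in P}I(y)}\;\bE\big[E_z^{\om_P}[Y\wedge M]\,\big|\,\cF_h\big]\,dP .
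\]
We insert \eqref{hazard}, Lemma \ref{lem:trap} and \eqref{weight}. Since $m_k\ell_k=(1-O(\eps))\delta_kN/2\theta$ for large $N$, \eqref{vitali} yields
\[
\bE[Y_h\wedge M]\ge\bP(G_h)\,e^{N(\Phi(\theta)-O(\eps))-o(N)} .
\]
The random variables $n^{-1}\sum_{h\le n}Y_h\wedge M$ are bounded by $M$ and by $\cT_{n+N^2}/n$. By \eqref{lln} and Fatou's lemma for bounded variables,
\[
\frac1w\ge\limsup_{n\to\infty}\frac1n\sum_{h\le n}\bE[Y_h\wedge M]\ge e^{N(\Phi(\theta)-O(\eps))-o(N)} .
\]
As $\eps$ is arbitrary, $\limsup_NN^{-1}\ln v\le-\Phi(\theta)$. This completes the proof of Theorem \ref{teo1}.\qed

\section{Proof of Theorem \ref{teo2}}\label{sec:phi}

By \eqref{zetaup} and \eqref{zetalow}, $0<\zeta<\infty$ on $(a_c,\infty)$, and in particular $\theta_0<\infty$. The integrand in $\Phi$ is continuous and nondecreasing in $\theta$, and it tends to zero as $\theta\downarrow0$. By \eqref{zetalow} it vanishes for $a\ge a_c+1+C\theta^{1/(d-1)}$. Dominated convergence gives (i), and the upper bound in (ii) follows as well. By \eqref{zetaup}, the integrand is at least $\frac12$ for $a_c<a\le c\,\theta^{1/(d-1)}$, which gives the lower bound.

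If $\theta_2>\theta_0$, the set $\{\zeta<2\theta_2\}$ has positive measure. On this set the integrand for $\theta_2$ is strictly larger than the one for $\theta_1$, because $\zeta>0$. Hence $\Phi(\theta_2)>\Phi(\theta_1)$, and (iii) follows from Theorem \ref{teo1}.\qed

\appendix
\section{Proof of Lemma \ref{lem:apriori}}\label{app}

Here $N$ is fixed. We first show that, for $t\geq1$,
\begin{equation}\label{heat}
\bP(X^1_t\le\sqrt t)\le C_Nt^{-4}.
\end{equation}
The distance from the origin of any visited point is at most the total size of the discoveries made so far. By Markov's inequality, the walk leaves $\Lambda:=\Lambda(t^5)$ before time $t$ with probability at most $Ct^{-4}$.

Tile $\R^d$ by cubes of side $b=\beta\ln t$, with $\beta>0$ small in terms of $N$. Except on an event of probability at most $C_Nt^{-4}$, every tile meeting $2\Lambda$ contains at least one and at most $(\ln t)^{d+1}$ points. Select one point in each of these tiles. For $x=x_0\in\om\cap\Lambda$, let $x_i$ be the selected point of the $i$-th tile above that of $x$, until $\Lambda$ is left. Then $c(x_i,x_{i+1})\ge m(x)e^{2\theta bi-CNb}$. For $\varphi$ supported in $\Lambda$, the Cauchy--Schwarz inequality gives
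\[
m(x)\varphi(x)^2\le Ce^{CNb}\sum_ie^{-\theta bi}\,c(x_i,x_{i+1})\big(\varphi(x_i)-\varphi(x_{i+1})\big)^2 .
\]
Summing over $x$, we get $\sum_xm(x)\varphi(x)^2\le t^{1/4}\cE(\varphi)$ for large $t$. The semigroup of the walk killed outside $\Lambda$ therefore has norm at most $e^{-t^{3/4}}$ on $L^2(m)$ at time $t$. So the walk stays in $\Lambda$ and ends below height $\sqrt t$ with probability at most
\[
e^{-t^{3/4}}\,m\big(\{x\in\om\cap\Lambda:x^1\le\sqrt t\}\big)^{1/2}\le C_Nt^Ce^{\theta\sqrt t-t^{3/4}} .
\]
This proves \eqref{heat}, and hence the bound on $\bE[\cT_n]$.

Discoveries of points of height at most $n$ occur at rate at most $Ce^{-(X^1_t-n)_+}$. By \eqref{heat}, the expected number of them after time $t_n=4n^2+1$ is at most $C_N$. The number of all discoveries before $t_n$ is dominated by a Poisson variable of mean $Ct_n$. This gives the bound on $V(n)$. The walk leaves $\Lambda(n^{10})$ before $t_n$ with probability at most $Ct_nn^{-10}$, and the last assertion follows from the Cauchy--Schwarz inequality.\qed

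\end{document}
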